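# Lefschetz fibrations fill the geography plane up to a bounded distance from the Bogomolov–Miyaoka–Yau line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every pair of integers $(a,b)$ with $0\le b\le 9a-189$ is the pair $(\chi_h,c_1^2)$ of a simply connected, minimal, nonspin symplectic 4-manifold that admits a Lefschetz fibration over the sphere. Above the Noether line, fibers of genus 2 and 19 suffice. Below it, the genus depends only on the distance to the line. This extends a theorem of Baykur, Korkmaz and Simone, who realized the region $0<b\le 2a$ with fibers of genus $a-1$.

## 1. Introduction

Unless another base is named, a *Lefschetz fibration* has base $S^2$, has fiber genus $g\ge2$, has at least one critical point, and is relatively minimal. Its total space is symplectic [GS, §10.2]. We write
$$\chi_h=(e+\sigma)/4,\qquad c_1^2=2e+3\sigma,$$
where $e$ is the Euler characteristic and $\sigma$ is the signature.

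A simply connected minimal symplectic 4-manifold has $c_1^2\ge0$. The symplectic Bogomolov–Miyaoka–Yau (BMY) conjecture predicts $c_1^2\le9\chi_h$. We ask which pairs $(a,b)=(\chi_h,c_1^2)$ between these bounds are realized by Lefschetz fibrations on such manifolds.

### Previous results

- Baykur, Korkmaz and Simone [BKS, Theorem 1] realize all pairs with $a\ge3$ and $0<b\le2a$ by nonspin fibrations of genus $a-1$. They treat $b=0$ in a remark. Akhmedov and Monden [AM] prescribe the fundamental group in a similar region.
- Nakamura [Na] realizes all pairs with $b\ge0$ and $2a-6\le b\le 5.5a-3$ in genus 2.
- Baykur and Hamada [BH] construct Lefschetz fibrations of every signature, so there are examples above the line $b=8a$.
- The *slope* of a fibration is $(c_1^2+8(g-1))/(\chi_h+g-1)$. Çengel and Korkmaz [CK] obtain slopes tending to 2. Altunöz and Çengel [AC] obtain slopes between 2 and 8, approaching 8, with fibers of large genus.

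If no Lefschetz fibration is required, the region of negative signature is filled [ABBKP, AP], and there are simply connected examples with $c_1^2/\chi_h\to9$; see for instance [Np, RU]. The best estimates I know for filled regions near the BMY line concern spin manifolds. They leave a gap of width $O(\chi_h^{6/7})$ [APU], or $O(\chi_h^{4/5}\log^2\chi_h)$ under Cramér's conjecture [FHP]. Rito and Roulleau [RR] use the Cartwright–Steger surface to construct a sequence of complex surfaces on the line $c_1^2=9\chi_h-18$.

### New results

**Theorem 1.** *For each pair of integers $(a,b)$ in the table, there is a Lefschetz fibration of the stated genus whose total space is a simply connected, minimal, nonspin symplectic 4-manifold with $\chi_h=a$ and $c_1^2=b$.*

| | Range of $a$ | Range of $b$ | Genus |
|---|---|---|---|
| (i) | $a\ge3$ | $0\le b\le 2a-5$ | $a-1-\lfloor b/2\rfloor$ |
| (ii) | $a\ge3$ | $2a-6\le b\le 5a-9$ | $2$ |
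| (iii) | $a\ge46$ | $2a+98\le b\le 9a-184$ | $19$ |

*In particular, every pair with $0\le b\le 9a-189$ is realized.*

Part (iii) is the main new statement. For each $a\ge46$, the theorem leaves only 184 of the $9a+1$ conjecturally possible values of $b$. If the symplectic BMY conjecture holds, the region is therefore optimal up to the additive constant. To my knowledge, no region of the form $0\le b\le9a-C$ was known to be filled even by simply connected minimal symplectic manifolds without a fibration.

Parts (i) and (ii) contain the whole region of [BKS] and lower the genus there from $a-1$ to $\max\{2,\,a-1-\lfloor b/2\rfloor\}$. The pairs in (ii) lie in Nakamura's region. We include a short proof that also gives the nonspin condition.

**Corollary 2.**

1. *For all integers $s\ge0$ and $a\ge s+184$, the manifold $(2a-1)\mathbb{CP}^2\,\#\,(2a-1-s)\overline{\mathbb{CP}}{}^2$ is homeomorphic to a minimal symplectic manifold with a genus-19 Lefschetz fibration.*
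2. *Every rational number in $(2,9)$ is the slope of a genus-19 Lefschetz fibration with simply connected minimal total space.*

The proof uses three operations that keep the genus fixed and change $(\chi_h,c_1^2)$ by $(0,1)$, $(1,2)$ and $(1,9)$.

The first is the lantern substitution, as in [BKS]. The second is a chain substitution, arranged so that it can be repeated indefinitely. The third cuts a fibration along a circle in its base and inserts the Cartwright–Steger surface, cut open along a circle in its Albanese torus. Any number of copies can be inserted between the same two end pieces, so the distance to the BMY line stays constant.

The repetition device is related to the arbitrarily long positive factorizations of [DKP, BMV]. Chain substitutions were used to lower slopes in [CK].

## 2. Conventions and two substitutions

A *positive word* is a word in right-handed Dehn twists $t_c$ about essential curves on the closed surface $\Sigma_g$. The rightmost factor acts first. The word $B^\phi$ is obtained from $B$ by replacing each $t_c$ with $t_{\phi(c)}=\phi t_c\phi^{-1}$.

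We write $=$ for equality of mapping classes and $\sim$ for Hurwitz equivalence of words. For every positive word $B$,
$$B\,t_c\sim t_{B(c)}\,B,\qquad t_c\,B\sim B^{t_c}\,t_c. \tag{1}$$
A positive word $W$ representing the identity defines a Lefschetz fibration $X_W$. Hurwitz moves, cyclic permutations and global conjugations do not change this fibration.

A genus-$g$ fibration $X$ with $n$ critical points has $e=n-4(g-1)$. Put
$$\mathbf v(X)=\Big(\frac{n+\sigma}{4},\ 2n+3\sigma\Big)=\big(\chi_h+g-1,\ c_1^2+8(g-1)\big).$$
We use the following standard facts.

- **(F1)** The numbers $n$ and $\sigma$ add under fiber sum. Thus fiber summing with $Y$ adds $\mathbf v(Y)$ to $(\chi_h,c_1^2)$.
- **(F2)** If the vanishing cycles normally generate $\pi_1(\Sigma_g)$, the total space is simply connected.
- **(F3)** A fiber sum of two Lefschetz fibrations is minimal [Us, Ba].
- **(F4)** Smooth and symplectic minimality agree [Li]. In particular, minimality does not depend on the symplectic form.

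**Lemma 3.** *Let $W=W't_{\delta_1}\cdots t_{\delta_k}$ be a positive word representing the identity. Suppose that $\delta_1,\dots,\delta_k$ are the boundary circles of an embedded connected subsurface $\Sigma'\subset\Sigma_g$ of genus $h$.*

*(a) The manifold $X_W$ contains a symplectic surface $\Theta$ of genus $h$ and square $-k$, disjoint from a regular fiber.*

*(b) If $(h,k)=(0,4)$, replacing the four boundary twists by the three twists of a lantern relation adds $(0,1)$ to $(\chi_h,c_1^2)$.*

*(c) If $(h,k)=(1,2)$, replacing the two boundary twists by the twelve twists of a 3-chain relation adds $(1,2)$ to $(\chi_h,c_1^2)$.*

*Both substitutions preserve minimality.*

*Proof.* (a) The curves $\delta_i$ are disjoint, so their critical points can be moved into one fiber. Gompf's construction [GS, §10.2] gives a symplectic form for which all fiber components are symplectic. Let $\Theta$ be the component obtained from $\Sigma'$ by collapsing each boundary circle. It meets the rest of its fiber positively and transversely in $k$ points. Its intersection number with the fiber class is zero, so $\Theta^2=-k$.

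(b) The substitution is the rational blowdown of the $(-4)$-sphere $\Theta$ [EG]. It changes $(e,\sigma)$ by $(-1,1)$. By Dorfmeister [Do], rationally blowing down a symplectic $(-4)$-sphere in a minimal symplectic 4-manifold gives a minimal manifold.

(c) Capping the boundary of $\Sigma'$ turns the chain relation into a genus-one fibration with twelve critical points and two disjoint $(-1)$-sections. Its total space is the rational elliptic surface $E(1)$. Blow down the two sections. This gives a symplectic manifold $M$ with $(e,\sigma)=(10,-6)$ and a pencil of tori $C$ of square 2, Poincaré dual to $c_1(M)$.

The fibration over a disk with fiber $\Sigma'$ and the twelve chain twists has total space $M\setminus\nu C$. The fibration with the two boundary twists has total space $\nu\Theta$. The substitution replaces the second of these by the first.

On both boundaries the induced open book is the standard one on a circle bundle: the binding consists of two circle fibers, and the pages are sections over the twice-punctured torus. The identification of open books can therefore be taken to be a map of circle bundles. So the new manifold is the symplectic sum of $X_W$ and $M$ along $\Theta$ and $C$, after rescaling to match areas. The pair $(e,\sigma)$ changes by $(10,-6)$, which gives the stated change in $(\chi_h,c_1^2)$.

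Usher's theorem [Us, Theorem 1.1] says that a symplectic sum along surfaces of positive genus is minimal unless one of the following holds:

- the complement of one of the surfaces contains a symplectic $(-1)$-sphere;
- one summand is an $S^2$-bundle with the surface as a section.

Suppose $X_W$ is minimal. Every symplectic $(-1)$-sphere in $M$ has $c_1=1$ and so meets $C$. This excludes the first case. An $S^2$-bundle over a torus has $\chi_h=c_1^2=0$, whereas $\chi_h(M)=1$. If $X_W$ were such a bundle, a ruling sphere would have intersection number $\pm1$ with $\Theta$, and the intersection form of $X_W$ would have rank two. Its Lefschetz fibration would then give $X_W$ a fiber class of square zero on which the canonical class is $2g-2>0$. On an $S^2$-bundle over a torus, the canonical class is nonpositive on every square-zero class of positive area. This excludes the second case. ∎

## 3. Moving parallel to the Noether line

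**Proposition 4.** *Let $g\ge2$, $m\ge0$ and $0\le j\le2g+2$. There is a genus-$g$ Lefschetz fibration $X_{g,m,j}$ with minimal total space and*
$$(\chi_h,c_1^2)=(g+1+m,\ 2m+j).$$
*Its vanishing cycles normally generate $\pi_1(\Sigma_g)$. The complement of a regular fiber contains a closed oriented surface of odd square.*

*Proof.* Put $r=2g+2$. Let $c_1,\dots,c_{2g+1}$ be the standard chain on $\Sigma_g$, and write $t_i=t_{c_i}$. The hyperelliptic relation
$$(t_1\cdots t_{2g}t_{2g+1}^2t_{2g}\cdots t_1)^2=1$$
defines a fibration $H$ on $\mathbb{CP}^2\#(4g+5)\overline{\mathbb{CP}}{}^2$, with $\mathbf v(H)=(g,4g-4)$. The proof of [BKS, Lemma 4] rewrites this relation, by Hurwitz moves and a cyclic permutation, as $D'G\,t_1^{2r}=1$, where
$$D'=t_1^{t_2}t_2^{t_3}\cdots t_{2g}^{t_{2g+1}}\cdot t_{2g+1}^{t_{2g}}\cdots t_4^{t_3},\qquad G=t_3^{t_2}t_2^{t_1}.$$

**Step 1: a word that converts one twist into another.** As noted in [BKS], $G(c_1)=c_3$. Indeed, $G=t_2t_3t_2^{-1}t_1t_2t_1^{-1}$, and $t_it_{i+1}(c_i)=c_{i+1}$.

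For every integer $k$, define the positive word $D_k=D'G^{t_3^k}$. Since $t_3^kGt_3^{-k}=Gt_1^kt_3^{-k}$, we have
$$D_k=t_1^{\,k-2r}\,t_3^{-k}. \tag{2}$$
The class $G^{t_3^k}$ also sends $c_1$ to $c_3$. By (1), $G^{t_3^k}t_1\sim t_3G^{t_3^k}\sim G^{t_3^{k+1}}t_3$. Hence
$$D_k\,t_1\sim D_{k+1}\,t_3\qquad\text{for all }k. \tag{3}$$
In particular, $D_rt_1^rt_3^r$ is a monodromy word of $H$.

**Step 2: the words $W_m$.** Put $x=c_1$ and $y=c_3$. A regular neighborhood $\Sigma'$ of $c_1\cup c_2\cup c_3$ is a torus with two boundary circles $d,d'$, and its complement is connected. The curves $x,y$ cut $\Sigma'$ into two pairs of pants, bounded by $x,y,d$ and by $x,y,d'$.

Write the 3-chain relation as $(t_2t_1t_3)^4=t_dt_{d'}$. With $T=(t_2t_1t_3)^3t_2$, it reads
$$T\,t_xt_y=t_dt_{d'}. \tag{4}$$

Each of the pairs $(c_1,c_3)$, $(x,d)$, $(y,d')$ consists of disjoint curves whose union has connected complement. So there are mapping classes $\phi,\psi$ with
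$$\phi(c_1,c_3)=(x,d),\qquad \psi(c_1,c_3)=(y,d').$$
Put $U_k=D_k^\phi$ and $V_k=D_k^\psi$. By (2) and (3),
$$U_k=t_x^{k-2r}t_d^{-k},\qquad V_k=t_y^{k-2r}t_{d'}^{-k}, \tag{5}$$
$$U_kt_x\sim U_{k+1}t_d,\qquad V_kt_y\sim V_{k+1}t_{d'}. \tag{6}$$
Define
$$W_m=U_{r+m}\,V_{r+m}\,T^m\,(t_xt_yt_dt_{d'})^r.$$
By (4) and (5), this positive word represents the identity. The classes $U_k,V_k,T$ fix each of $x,y,d,d'$. By (1), twists about these four curves can be moved through these blocks without changing any letter.

**Step 3: invariants and minimality.** We have $W_0\sim(U_rt_x^rt_d^r)(V_rt_y^rt_{d'}^r)$. Thus $X_{W_0}$ is a fiber sum of two copies of $H$. It is minimal and has $(\chi_h,c_1^2)=(g+1,0)$.

In $W_m$, replace one factor $t_dt_{d'}$ by $Tt_xt_y$. Move the new $t_x$ next to $U_{r+m}$ and the new $t_y$ next to $V_{r+m}$, and apply (6). This restores the factor $t_dt_{d'}$ and gives a word Hurwitz equivalent to $W_{m+1}$. By Lemma 3(c) and induction, $X_{W_m}$ is minimal, with invariants $(g+1+m,2m)$.

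Now regroup the last factor of $W_m$ as
$$(t_x^2t_dt_{d'})^{g+1}\,(t_y^2t_dt_{d'})^{g+1}.$$
Removing an annular neighborhood of $x$ from $\Sigma'$ leaves a four-holed sphere, bounded by $d$, $d'$ and two copies of $x$. It carries a lantern relation in which one of the three interior curves is $y$. Of the other two, one bounds a one-holed torus and the other is nonseparating in $\Sigma_g$. So all three are essential. The same holds with $x$ and $y$ exchanged.

Perform these lantern substitutions on the first $j$ of the $2g+2$ blocks, and call the result $X_{g,m,j}$. By Lemma 3(b), it is minimal and has the stated invariants.

**Step 4: the fundamental group.** The final word contains $t_y$. This is clear for $j=0$, and for $j\ge1$ the first lantern substitution supplies it.

Put $c_i'=\psi(c_i)$, so that $c_1'=y$. The block $V_{r+m}$ contains the twists about $t_{c_{i+1}'}(c_i')$ for $1\le i\le2g$. Based at the intersection point of $c_i'$ and $c_{i+1}'$, this curve represents $c_i'(c_{i+1}')^{\pm1}$. By induction on $i$, every $c_i'$ lies in the normal closure of the vanishing cycles. These curves normally generate $\pi_1(\Sigma_g)$.

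**Step 5: an odd class.** If $j=0$, the word contains $t_xt_yt_d$, and Lemma 3(a) gives a sphere of square $-3$. If $j\ge1$, there is a separating vanishing cycle, and hence a fiber component of square $-1$. ∎

## 4. Filling in a monodromy of order three

Call a diffeomorphism of $\Sigma_{19}$ *special* if it has order three and exactly three fixed points. We use the same word for its mapping class.

The quotient of $\Sigma_{19}$ by a special map has genus 6. The three local monodromies of the covering are nonzero elements of $\mathbb Z/3$ with sum zero, so they are equal. By Nielsen's classification of periodic maps [Ni], if $\rho$ is special, then every special map is conjugate to $\rho$ or to $\rho^{-1}$ by an orientation-preserving diffeomorphism.

**Lemma 5.** *There is a genus-19 Lefschetz fibration $Z$ with 61 critical points and signature $-9$ that has the following property. For every special $\rho$, it has a monodromy word $PP'$ in which $P$ represents $\rho$ and $P'$ represents $\rho^{-1}$.*

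*Proof.* By Nielsen's classification, it suffices to construct $Z$ together with one embedded circle of regular values whose monodromy is special. The two complementary disks then give $P$ and $P'$, after conjugating and possibly exchanging them.

**A linear system.** Let $B$ be the smooth projective curve with affine equation $\eta^3=\xi^7-1$. It has genus 6 and one point $p$ at infinity. The function $\xi$ has a triple pole at $p$ and three simple zeros.

Let $L=\mathcal O_B(p)$, and let $s_1$ be a section of $L$ with divisor $p$. Then $s_3=\xi s_1^3$ is a section of $L^3$ with three simple zeros, and $s_3(p)\ne0$.

Let $R\to B$ be the projective completion of $L^{-1}$, with fiber coordinates $[z:w]$, where $z\in L^{-1}$ and $w\in\mathbb C$. The section $B_\infty=\{w=0\}$ has square 1. For $\lambda\in\mathbb{CP}^4$, consider the curve
$$C_\lambda:\quad \lambda_0w^3+\lambda_1(s_1z)w^2+\lambda_2(s_1z)^2w+\lambda_3(s_1z)^3+\lambda_4s_3z^3=0.$$
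These curves have class $3B_\infty$ and square 9. The system has no base points, because $w^3$, $(s_1z)^3$ and $s_3z^3$ have no common zero.

**Nonreduced members have codimension at least two.** The section $\{z=0\}$ is a multiple component only if $\lambda_0=\lambda_1=0$. The ruling fiber over $p$ is a component only if $\lambda_0=\lambda_4=0$.

The complement of these two curves is $(B\setminus p)\times\mathbb C$, with coordinate $u=w/(s_1z)$ on the second factor. There the equation is
$$\lambda_4\xi+q(u)=0,\qquad q(u)=\lambda_0u^3+\lambda_1u^2+\lambda_2u+\lambda_3.$$
Assume $(\lambda_0,\lambda_1)\neq(0,0)$, so that $q$ is nonconstant. If $\lambda_4\ne0$, the left side has finitely many critical points, so the curve is reduced in this chart. If $\lambda_4=0$, it is reduced there unless $q$ has a repeated root. Every exceptional case thus imposes two independent conditions on $\lambda$.

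**A loop with special monodromy.** Let $\ell_0\subset\mathbb{CP}^4$ be the pencil $s_3z^3=tw^3$. For $t\in\mathbb C^*$, its member is the smooth connected cyclic triple cover of $B$ branched at the three zeros of $s_3$. It has genus 19.

The map $[z:w]\mapsto[e^{i\theta/3}z:w]$ carries the member $t=1$ to the member $t=e^{i\theta}$. So the monodromy around $|t|=1$ is a generator of the deck group, which is special.

**The fibration.** Choose a general line $\ell$ close to $\ell_0$. All its members are reduced. By Bertini's theorem, it has nine transverse base points. It contains an embedded circle close to $\{|t|=1\}$. The two circles are homotopic within the open set of smooth members, so the new circle also has special monodromy.

Blow up the base points. This gives a holomorphic fibration $Z=R\,\#\,9\overline{\mathbb{CP}}{}^2\to\ell$ with isolated critical points. Morsify it near these points, away from the chosen circle, so that all critical points are of Lefschetz type and lie in distinct fibers. We have $e(Z)=-20+9=-11$ and $\sigma(Z)=-9$. The number of critical points is $-11+72=61$.

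**Relative minimality.** An inessential vanishing cycle would give a sphere $A$ with $A^2=-1$ and $A\cdot F=0$, where $F=3B_\infty-\sum E_i$ is the fiber class and the $E_i$ are the exceptional classes. A sphere has degree zero over $B$. Hence $[A]=k\Phi+\sum m_iE_i$, where $\Phi$ is the ruling class. The equation $A^2=-1$ forces $[A]=k\Phi\pm E_i$ for one $i$. Then $A\cdot F=3k\pm1\neq0$, a contradiction. ∎

## 5. Moving parallel to the BMY line

We use the following known facts about the Cartwright–Steger surface $S$.

- It has $e(S)=3$ and $\sigma(S)=1$. Its Albanese map $S\to E$ is a genus-19 fibration over $E=\mathbb C/\mathbb Z[\omega]$, where $\omega=e^{2\pi i/3}$ [CKY].
- It has an automorphism $\tau$ of order three that covers multiplication by $\omega$. Each of the three invariant fibers contains exactly three fixed points of $\tau$ [CKY].
- The invariant fibers are smooth and the fibration is stable [Ri, KY]. It is therefore a relatively minimal Lefschetz fibration over $E$, with $e(S)=3$ critical points.

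**Lemma 6.** *There is a nonseparating simple closed curve $\gamma\subset E$ of regular values whose monodromy is a product $\beta=\rho_1\rho_2$ of two special classes.*

*Proof.* Multiplication by $\omega$ fixes the points $0$ and $q=(1-\omega)/3$ of $E$, since $\omega q-q=\omega$. Let $I$ be the image in $E$ of the segment $[0,q]$. The arcs $I$ and $\omega I$ meet only at their endpoints. Their union $\gamma$ represents $\pm\omega\in\mathbb Z[\omega]=H_1(E)$, so it is nonseparating. Perturb $I$ relative to its endpoints so that both arcs avoid the critical values.

Let $h:F_0\to F_q$ be parallel transport between the fibers along $I$. Then $\tau h\tau^{-1}$ is parallel transport along $\omega I$. So the monodromy of $\gamma$ is
$$(h^{-1}\,\tau|_{F_q}\,h)\,(\tau|_{F_0})^{-1}.$$
Both factors are special. ∎

Baykur, Stipsicz and Szabó [BSS] give an explicit genus-19 fibration over the torus with $(e,\sigma)=(3,1)$ whose handle monodromies are products of two special classes. It can be used in place of $S$ below.

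**Proposition 7.** *For every $N\ge0$ there is a genus-19 Lefschetz fibration $Y_N$ over $S^2$ with*
$$\mathbf v(Y_N)=(26+N,\ 190+9N).$$

*Proof.* For $i=1,2$, take the words $P_i,P_i'$ that Lemma 5 gives for $\rho_i$. Let $Y_0$ be the fibration with word
$$(P_1P_2)(P_2'P_1').$$
A cyclic permutation of this word is $(P_1'P_1)(P_2P_2')$. So $Y_0$ is a fiber sum of two copies of $Z$. It has 122 critical points and signature $-18$.

The circle in the base that separates $P_1P_2$ from $P_2'P_1'$ has monodromy $\beta$. It splits $Y_0$ into fibrations $Y^+$ and $Y^-$ over disks. Their boundaries are the mapping torus $M_\beta$ and its orientation reverse $-M_\beta$.

Cut $S$ along the preimage of $\gamma$. The result is a Lefschetz fibration $V$ over an annulus, with three critical points and boundary $(-M_\beta)\sqcup M_\beta$. Since $S=V\cup(M_\beta\times[0,1])$, Novikov additivity gives $\sigma(V)=1$.

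Glue by isomorphisms of surface bundles to form
$$Y_N=Y^+\cup\underbrace{V\cup\dots\cup V}_{N}\cup\,Y^-.$$
The base is a union of two disks and $N$ annuli, so it is a sphere. All critical points are of Lefschetz type with the correct orientation, and all vanishing cycles are essential.

There are $122+3N$ critical points. Novikov additivity gives $\sigma(Y_N)=-18+N$. The formula for $\mathbf v(Y_N)$ follows. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Every example will be some $X_{g,m,j}$, or a fiber sum of it with other Lefschetz fibrations. Such a manifold is simply connected by Proposition 4 and (F2). It is minimal by Proposition 4 or (F3). It is nonspin because the surface of odd square survives fiber sums. It remains to choose the parameters.

(i) Put $m=\lfloor b/2\rfloor$, $j=b-2m$ and $g=a-1-m$. The inequality $b\le2a-5$ gives $g\ge2$. Then $X_{g,m,j}$ has invariants $(a,b)$.

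(ii) Xiao's genus-2 fibration has seven critical points and signature $-3$ (see [BK]), so it has $\mathbf v=(1,5)$. Fiber sum $X_{2,m,j}$ with $l$ copies of it, where $m+l=a-3$. The result has $\chi_h=a$ and
$$c_1^2=2m+j+5l=2a-6+3l+j.$$
As $l$ ranges over $0,\dots,a-3$ and $j$ over $0,\dots,6$, this takes every integer value from $2a-6$ to $5a-9$.

(iii) Fiber sum $X_{19,m,j}$ with $Y_N$, where $m+N=a-46$. By (F1) and Propositions 4 and 7,
$$\chi_h=(20+m)+(26+N)=a,$$
$$c_1^2=(2m+j)+(190+9N)=2a+98+7N+j.$$
Let $N$ range over $0,\dots,a-46$ and $j$ over $0,\dots,40$. Then $c_1^2$ takes every integer value from $2a+98$ to
$$2a+98+7(a-46)+40=9a-184.$$

Finally, suppose $0\le b\le9a-189$, so that $a\ge21$. If $a\le45$, then $9a-189\le5a-9$, and (i) or (ii) applies. If $a\ge46$, then $2a+98\le5a-9$, so the three ranges together cover $0\le b\le9a-184$. ∎

**Proof of Corollary 2.** For the first statement, apply (iii) with $b=8a+s$. The resulting manifold has odd intersection form, $b_2^+=2a-1$ and signature $s$. Freedman's theorem identifies its homeomorphism type.

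For the second, let $p,q$ be positive integers with $2<p/q<9$. For large $k$, the pair $(a,b)=(kq-18,\ kp-144)$ lies in range (iii). The slope of the corresponding fibration is $(b+144)/(a+18)=p/q$. ∎

## 7. The genus far below the Noether line

The genus in Theorem 1(i) is unbounded. This section gives a conditional reason why that is unavoidable. Nothing above depends on it.

Let $X$ be simply connected and symplectic with $b_2^+>1$, and put $c=\chi_h-c_1^2$. Following Mariño, Moore and Peradze [MMP], say that $X$ has *superconformal simple type* if
$$\sum_K(-1)^{(w^2+K\cdot w)/2}\,SW_X(K)\,(K\cdot h)^i=0\qquad(0\le i\le c-4)$$
for characteristic $w$ and all $h\in H_2(X;\mathbb R)$. Feehan and Leness [FL] derive this property for all such $X$ from their $SO(3)$-monopole cobordism formula, which rests on an analytic gluing hypothesis. We keep the property as an assumption.

**Proposition 8.** *If such an $X$ has superconformal simple type and admits a genus-$g$ Lefschetz fibration, then $g\ge(\chi_h-c_1^2-1)/2$.*

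*Proof.* Take $h$ to be the fiber class $F$, and group the basic classes by the value $k=K\cdot F$. The identities become $\sum_k n_kk^i=0$ for $0\le i\le c-4$.

The number $k$ is even, and $|k|\le2g-2$ by the adjunction inequality. So there are at most $2g-1$ values of $k$. The canonical class is the only basic class with $k=2g-2$ [Si], and its invariant is $\pm1$ by Taubes's theorem. Hence $n_{2g-2}\neq0$.

If $c-4\ge2g-2$, the Vandermonde determinant would force every $n_k$ to vanish. Therefore $c\le2g+1$. ∎

Under this assumption, the genus in Theorem 1(i) has the optimal order of growth in every sector $b\le(1-\varepsilon)a$ with $\varepsilon>0$.
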